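\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\core}{core}

\title{Cotangent bundles of exotic 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that two closed simply connected smooth 4-manifolds have symplectomorphic cotangent bundles if and only if they are homeomorphic. Hence the symplectic structure of $T^*X$ does not determine the smooth structure of $X$, which answers a question of Arnold and Eliashberg. The main tool is an operation reminiscent of Haug's Lagrangian antisurgery. It removes a graph of double points from an immersed Lagrangian by collapsing an isotropic 3-disc, and it takes the place of the Whitney trick.
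\end{abstract}
\maketitle

\section{Introduction}
The cotangent bundle of a closed manifold $X$ carries a canonical symplectic form, and a basic problem is to determine how much of $X$ this form remembers. The strongest version of the problem goes back to Arnold and Eliashberg (see \cite{Arnold} and \cite[Chapter 14]{MS}). It asks whether a symplectomorphism $T^*X\cong T^*X'$ forces $X$ and $X'$ to be diffeomorphic.

The known results point towards a positive answer. The cotangent bundle determines the simple homotopy type of $X$ \cite{AK}, and it distinguishes many exotic spheres from the standard one \cite{Abouzaid,EKS,AG}. These results do not apply to the exotic smooth structures on simply connected 4-manifolds. We show that the cotangent bundle detects none of them.

\subsection*{Terminology and notation}
Manifolds are smooth. We use the same symbol for a Lagrangian or Legendrian immersion and for its image. The completion of a Liouville domain $M$ is $\widehat M$. Suppose that $W$ is a Weinstein domain, $X_0$ is a compact manifold, and $\Lambda:\partial X_0\to\partial W$ is a Legendrian embedding. Then $W\cup_\Lambda T^*X_0$ denotes the result of attaching $T^*X_0$ along $\Lambda$, with one Weinstein handle for each handle of $(X_0,\partial X_0)$; see \cite{EGL}. Up to Weinstein homotopy it depends only on the isotopy class of $\Lambda$.

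\subsection{The main result}
\begin{thm}\label{thm:main}
Let $X$ and $X'$ be closed simply connected smooth 4-manifolds. Then $T^*X$ and $T^*X'$ are symplectomorphic if and only if $X$ and $X'$ are homeomorphic.
\end{thm}

For example, the infinitely many smooth structures on the K3 surface constructed in \cite{FS} all have the same symplectic cotangent bundle. Likewise, the cotangent bundle of any homotopy 4-sphere is symplectomorphic to $T^*S^4$. Our symplectomorphisms come from an infinite process, and we do not claim that they are conical at infinity or that the unit cotangent bundles are contactomorphic.

\subsection{From $h$-cobordisms to Legendrians}
The first step expresses the difference between $X$ and $X'$ as a single, degenerate self-crossing of a Legendrian.

\begin{thm}\label{thm:legendrian}
Let $X$ and $X'$ be homeomorphic, closed and simply connected. There are a subcritical Weinstein domain $W$ of dimension 8, a compact 4-manifold $X_0$, and Legendrian immersions $\Lambda_t:\partial X_0\to\partial W$, for $t$ near $0$, with the following properties. The immersion $\Lambda_t$ is an embedding for $t\ne0$, the double locus of $\Lambda_0$ is a graph $K$, and for small $\varepsilon>0$ the completions of
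\[
M_\pm=W\cup_{\Lambda_{\pm\varepsilon}}T^*X_0
\]
are symplectomorphic to $T^*X$ and $T^*X'$ respectively.
\end{thm}

The vertices of $K$ are the handles of an $h$-cobordism from $X$ to $X'$, and its edges are the trajectories between them. Theorem \ref{thm:legendrian} is proved in Section \ref{sec:leg}.

\subsection{Collapsing an isotropic disc}
Lagrangian antisurgery \cite{Haug} modifies a Lagrangian by collapsing an isotropic disc with boundary on it, and so creates a double point. We use a similar operation to remove double points. The trace of $\Lambda_t$ is an immersed Lagrangian with double locus $K$. In Section \ref{sec:collapse} we attach to it an isotropic 3-disc, pinched along $K$, which we call a \emph{strip}. Collapsing the strip brings two sheets of the Lagrangian close together over a large region, and there they can be separated by Morse theory. Strips exist because they are subcritical. The result is a symplectic embedding of $M_-$ into $\widehat M_+$.

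\subsection{Reversing the construction}
When a strip is moved, it will in general cross the Lagrangian, and its boundary will cross other double loci. We prove in Section \ref{sec:cross} that neither event changes the result of the collapse. This allows us to invert our embeddings up to isotopy in Section \ref{sec:reverse}, and gives the following.

\begin{thm}\label{thm:invert}
For the domains constructed in the proof of Theorem \ref{thm:legendrian}, the completions $\widehat M_+$ and $\widehat M_-$ are symplectomorphic.
\end{thm}

\subsection{Relation to other work}
The closest earlier result is due to Knapp \cite{Knapp}, who proved that homeomorphic orientable \emph{open} 4-manifolds have symplectomorphic cotangent bundles. In that case all Weinstein handles are subcritical, whereas the cotangent bundle of a closed manifold has a critical handle which is not flexible. The recent counterexample to the nearby Lagrangian conjecture \cite{OpenAI} is diffeomorphic to the base, so it leaves our question open.

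We take from \cite{Haug} the fronts $\pm k^{3/2}$, which are in turn based on \cite{DR}. Lemma \ref{lem:double} is close to the Liouville connected sums of \cite{Avdek} and the Legendrian doubles of \cite{CoEk}. Other Lagrangian versions of the Whitney trick appear in \cite{EG98}, after stabilization, and in \cite{EMu}, for loose Legendrians. Lemma \ref{lem:mazur} is Mazur's trick, as used in \cite{EG91,Courte}.

\section{From $h$-cobordisms to Legendrians}\label{sec:leg}

\subsection{A three-dimensional model}
By Wall \cite{Wall}, there is an $h$-cobordism from $X$ to $X'$ with $m\geq1$ handles of index 2, $m$ handles of index 3, and no others. Its middle level $N$ is simply connected. It contains transverse families $A=\bigsqcup A_i$ and $B=\bigsqcup B_j$ of embedded spheres with trivial normal bundles and $A_i\cdot B_j=\delta_{ij}$. Surgery on $A$ gives $X$, and surgery on $B$ gives $X'$. A finger move of $B$ through $A$ adds two intersection points and adds a relation to $\pi_1(N\smallsetminus(A\cup B))$. After finitely many such moves this group is trivial (see \cite{Casson} and \cite[Section 1]{MeS}), and further moves keep it so.

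We copy the intersection pattern in dimension three. Let $Q=B^2\times[-1,1]\subset\R^3$. Create $m$ cancelling pairs of critical points of the function $x_3$. This gives a Morse function $f$ with critical points of index 1 on the level $-\frac12$ and of index 2 on the level $\frac12$, and a gradient-like field $\xi$. Outside a compact subset of $\inte Q$ they equal $x_3$ and $\partial/\partial x_3$. The ascending circles $\alpha_i$ and descending circles $\beta_j$ in $f^{-1}(0)$ satisfy $\alpha_i\cdot\beta_j=\delta_{ij}$.

By changing $\xi$ we apply finger moves to the $\beta_j$ until each $\alpha_i\cap\beta_j$ is non-empty and has at least as many points as $A_i\cap B_j$. Then we apply finger moves in $N$ until the numbers agree. Let $K$ be the union of the critical points of $f$ and the trajectories between them. It is a connected graph, and its edges correspond to the points of $A\cap B$.

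\begin{lem}\label{lem:phi}
After adjusting $\xi$ without changing the circles, there is a function $\varphi:\R^3\to\R$ such that:
\begin{enumerate}
\item $\varphi=x_3$ outside a compact subset of $\inte Q$;
\item $\varphi$ and $d\varphi$ vanish on $K$, and $\xi\varphi>0$ off $K$;
\item $\varphi$ is Morse--Bott along the open edges of $K$;
\item there is a vector field $\zeta$ near $K$ with $\zeta\varphi=\varphi$.
\end{enumerate}
\end{lem}
\begin{proof}
Take cylindrical coordinates with $\xi=r\partial_r-w\partial_w$ near each point of index 1, and with $\xi=-r'\partial_{r'}+w'\partial_{w'}$ near each point of index 2. Extend them along the edges by the flow. We may assume that near each open edge $rr'=1$, and that the first integrals $u=r'w'$ and $v=rw$ agree with the angles $\theta$ and $\theta'$ up to signs and additive constants.

Choose a function $a$ with $a'>0$ which equals $e^{-1/r^2}$ for small $r$ and $r^2$ for large $r$. Near the open edges put
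\[
\varphi_0=a(r)u^2-a(r')v^2 .
\]
Near a vertex of index 1 this extends as $a(r)b(\theta)-w^2$, where $b\ge0$ vanishes exactly in the directions of the edges. Vertices of index 2 are symmetric. Then $\varphi_0$ satisfies (2) and (3) near $K$. For (4), patch together $\frac12(u\partial_u+v\partial_v)$, the field $\frac12(r^3\partial_r+w\partial_w)$, and its analogue for index 2.

Let $T_\pm\in[0,\infty]$ be the forward and backward exit times from a box slightly smaller than $Q$. Let $k$ decrease strictly on $[0,T]$ and vanish on $[T,\infty]$. The function $g=k(T_+)-k(T_-)$ vanishes on the neighbourhood $\{T_\pm\ge T\}$ of $K$, which is small for large $T$, and $\xi g>0$ elsewhere. Let $\chi$ be a cut-off function equal to 1 near this neighbourhood. For large $C$, the function $\chi\varphi_0+Cg$ satisfies (2)--(4) on the box. Multiply it by a small constant and extend it, increasing along vertical lines, so that (1) holds.
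\end{proof}

\subsection{Decomposing $X$ and $X'$}
Let $\Sigma$ be a regular neighbourhood of $\alpha\cup\beta$ in $f^{-1}(0)$, and let $H\subset Q$ be the closure of the union of the trajectories that meet $\Sigma$. Then $H$ is a neighbourhood of $K$, homotopy equivalent to $K$. It is a cobordism with vertical boundary $\partial\Sigma\times[-1,1]$ between surfaces $\partial_\pm H$ without closed components, and $H_*(H,\partial_\pm H)=0$. Gluing along the vertical boundary gives a cobordism between closed surfaces,
\[
Z=H\cup(\partial_+H\times[-1,1]).
\]
We extend $f$, $\varphi$ and $\xi$ to $Z$, and to collars outside $Z$, without new critical points.

Let $\Delta$ be a disc and let $c_t:\Delta\to[-1,1]$, for $|t|<1$, be functions with a single critical point, a saddle of value $t$. We require them to have a common restriction $c$ to $\partial\Delta$, whose critical points are two maxima of value $1$ and two minima of value $-1$. Put
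\[
U_t=\{(x,y)\in Z\times\Delta\mid f(x)=c_t(y)\}.
\]
For $t\neq\pm\frac12$ this is a 4-manifold. Its boundary $Y$ does not depend on $t$ and has four sheets over $\inte Z$. Let $U=U_{-3/4}$ and $U'=U_{3/4}$. Interpolating linearly between $f$ and $\varphi$ shows that $Y$, $U$ and $U'$ can equally be defined using $\varphi$.

Up to diffeomorphism, $c_t$ for $t$ near $-1$ is a small perturbation of the function $2s^2-1$ on the square $[-1,1]\times[0,1]$. The perturbation is needed only over regular values of $\varphi$. Hence
\begin{equation}\label{eq:U}
U\cong\Gamma\times[0,1],\quad \Gamma=Z\cup_{\partial_-Z}Z,\qquad\text{and likewise}\qquad U'\cong\Gamma'\times[0,1],\quad\Gamma'=Z\cup_{\partial_+Z}Z .
\end{equation}

Let $K_0$ and $K_1$ be the lifts of $K$ to two of the sheets of $Y$. In a collar $Y\times\R$, their neighbourhoods are identified with a neighbourhood of $K$ in $\R^3\times\R$.

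\begin{prop}\label{prop:top}
There is a compact 4-manifold $X_0$ with boundary $Y$ such that the following hold, where $\mathbf W$ is obtained by attaching $X_0$ to $Z$ along the projection $Y\to Z$.
\begin{enumerate}
\item $X\cong X_0\cup U$ and $X'\cong X_0\cup U'$, and the natural maps from $X$ and $X'$ to $\mathbf W$ are homotopy equivalences.
\item The inclusions of neighbourhoods of $K_0$ and $K_1$ in a collar of $\partial X_0$ extend to disjoint embeddings $j_0,j_1:\R^4\to\inte X_0$. The two resulting null-homotopies of $K$ in $\mathbf W$ are homotopic rel $K$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\nu$ be the part of $U_0$ over $H$. Since the regular levels of $c_0$ consist of two arcs, $\nu$ is obtained from $\Sigma\times\Delta$ by attaching two 2-handles for each critical point of $f$. Their cores form spheres together with the annuli $\alpha_i\times(\text{descending arc of }c_0)$ and $\beta_j\times(\text{ascending arc of }c_0)$. These spheres meet as the circles do, and $\nu$ is a regular neighbourhood of their union. When $t$ passes $-\frac12$ or $\frac12$, the manifold $U_t$ changes by surgery on the first or the second family. In particular the spheres have trivial normal bundles. So $\nu$ embeds in $N$ as a plumbing neighbourhood of $A\cup B$.

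Consider the projection $\partial\nu\to\Delta$. The preimage of a radius ending at a maximum of $c$ is a copy of $\partial_+H$. It is a Seifert surface for the link $\partial\Sigma\times\{0\}$ and induces the product framing. Pushing it into $N\smallsetminus\nu$ and thickening it extends our embedding to $U_0=\nu\cup(\partial_+H\times\Delta)$. Set $X_0=N\smallsetminus\inte U_0$. Then $X\cong X_0\cup U$ and $X'\cong X_0\cup U'$. By \eqref{eq:U} we have $\mathbf W\simeq X\cup_\Gamma Z$, and the fold map $\Gamma\to Z$ is a homology equivalence which is onto on $\pi_1$. The same holds for $X'$, and this proves (1).

Removing a neighbourhood of the Seifert surface from $N\smallsetminus\inte\nu$ leaves a simply connected submanifold $X_1\subset X_0$ with $K_0,K_1\subset\partial X_1$. Its complement in $X$ is homotopy equivalent to $H\cup_{\partial_-H}H$, which has $H^2=0$. So $H_2(X,X_1)=0$, and the pair $(\mathbf W,X_1)$ is 2-connected.

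As $U_0$ is a two-sided hypersurface in $Z\times\Delta$, the bundles $TX_0\oplus\R$ and $TZ\oplus\R^2$ glue to a bundle over $\mathbf W$. It pulls back to $TN\oplus\R$, and over $H\subset\R^3$ it is framed. Homotope $K$ into $\alpha\cup\beta\subset N$ and choose a null-homotopy in $N$. The obstruction to extending the framing over it lies in $H^1(K;\Z/2)$.

This obstruction can be removed. Let $n:A\to\R$ be constant and integer-valued near each point of $A\cap B$. Change the embedding of $\nu$ by rotating the normal bundle of $A$ through the angle $2\pi n$. This adds to the obstruction the cochain whose value on an edge of $K$ is the value of $n$ at the corresponding point of $A\cap B$, and this cochain is arbitrary.

So we may assume that $K$ has a framed null-homotopy in $\mathbf W$. Compress it into $X_1$, once for $K_0$ and once for $K_1$. Since $\pi_1SO(4)=\pi_1SO(5)$, we obtain homotopies of framed graphs from $K_0$ and $K_1$ to small standard copies of $K\subset\R^4$ in two disjoint balls. In dimension four, general position turns these homotopies into an isotopy of $K_0\sqcup K_1$. Extend it to an ambient isotopy and pull the two balls back. This gives $j_0$ and $j_1$.
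\end{proof}

\subsection{Doubles of Legendrians}
Let $\Gamma$ be a compact connected Legendrian with non-empty boundary. Its \emph{double} is the closed Legendrian in a standard neighbourhood $J^1\Gamma$ whose front consists of the graphs of $\pm k^{3/2}$. Here $k\ge0$ is small, and vanishes transversely and exactly on $\partial\Gamma$. We identify the double with $\partial(\Gamma\times[0,1])$.

\begin{lem}\label{lem:double}
Let $\Lambda$ be the double of $\Gamma\subset\partial W$, and let $X=X_0\cup(\Gamma\times[0,1])$. Then $W\cup_\Lambda T^*X_0$ is Liouville homotopic to a domain obtained from $W\sqcup D^*X$ by attaching a Weinstein handle of index $i+1$ for each $i$-handle of $\Gamma$.
\end{lem}
\begin{proof}
Let $(P,\lambda_P)$ be a small Weinstein neighbourhood of $\Gamma$ in its cotangent bundle. We take its Liouville field tangent to $\Gamma$, with $\partial\Gamma\subset\partial P$ and one zero for each handle of $\Gamma$. Near $\Gamma$, the symplectization of $\partial W$ is an open subset of $\widehat P\times\Pi$, where $\Pi=\{(\rho,z)\mid\rho>0\}$. Its Liouville form is $\lambda=\lambda_P+\rho\,dz$.

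Add to $\rho\,dz$ the differential of a compactly supported function $h$, so as to create a source $o$ and a saddle $o'$ in $\Pi$. One incoming separatrix of $o'$ starts at $o$ and the other at $\rho=0$. There is a properly embedded invariant arc $\ell$ through $o$, disjoint from these separatrices, whose ends are rays $\{z=\mathrm{const}\}$. By rescaling $z$ we make $h$ and the width of $\ell$ as small as we like.

Let $\chi$ be a cut-off function on $\widehat P$ equal to 1 near $P$, and put $\lambda_t=\lambda+t\,d(\chi h)$ for $t\in[0,1]$. As $h$ is small, the Liouville field of $\lambda_t$ still moves $\widehat P\smallsetminus\inte P$ outwards. The new zeros of $\lambda_1$ are therefore the points $(y,o)$ and $(y,o')$, where $y$ is a zero of $\lambda_P$. The points $(y,o)$ build a copy of $P\times D^2=D^*(\Gamma\times[0,1])$, with zero section in $\Gamma\times\ell$. The points $(y,o')$ give handles of index $\operatorname{ind}(y)+1$ whose attaching spheres miss $\Gamma\times\ell$. These can be attached after $T^*X_0$. It remains to show that the Legendrian $\Lambda'\subset\partial W$ swept out by $\Gamma\times\ell$ is isotopic to $\Lambda$.

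Near $\partial\Gamma$ write $\lambda_P=x(d\theta-p\,dq)$, with $q\in\partial\Gamma$, $\partial P=\{x=1\}$ and $\Gamma=\{\theta=p=0\}$. Take any $t$ and any thin arc $\ell$ with ends as above, not necessarily invariant. Let $k$ be a small primitive of $(\rho\,dz+t\,dh)|_\ell$. The equations $x=1$, $p=0$, $\theta=-k$ define a Legendrian copy of $\partial\Gamma\times\ell$ in $\partial P\times\Pi$. Cut it off at $\rho=R\gg0$, and close it up by two copies of $\Gamma$ in $P\times\{\rho=R\}$, bent slightly in the $\theta$-direction near $\partial\Gamma$. The flow of $\lambda_t$ carries the result to a Legendrian in $\partial W$, which depends continuously on $(t,\ell,k)$. For $t=1$, the invariant arc and $k=0$, it is $\Lambda'$.

Now take $t=0$. Let $\ell$ be convex and symmetric in $z$, with $k=0$ at its tip. Flowing to the level $\rho=1$ sends the point over $(\rho,z)\in\ell$ to $x=1/\rho$. Since $dz+x\,d\theta=d(z+x\theta)-\theta\,dx$, the front is the product of $\partial\Gamma$ with the curve $(1/\rho,\,z-k/\rho)$. For $z>0$ we have $0<k<\rho z$, so this curve is a cusp with disjoint branches. For large $R$ the branches continue as two disjoint graphs over $\Gamma$. This is the double.
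\end{proof}

\subsection{Proof of Theorem \ref{thm:legendrian}}
Let $W=D^*(Z\times[0,1])$, with corners rounded. Its handles have index at most 2, and the Legendrian $Z\times\{1\}\subset\partial W$ is a deformation retract of $W$. Identify a neighbourhood of it with a large open subset of $J^1Z$, collars included.

Consider fronts in the $(c,z)$-plane made of four graphs $z_1>z_2,z_3>z_4$ over $-1<c<1$. We require that $z_2-z_3$ has a single, simple zero $c_*$, and that at both ends the two upper graphs meet in a cusp and so do the two lower ones. Substituting $c=\varphi(x)$ gives a Legendrian immersion of $Y$ in $J^1Z$. Two sheets can meet only where $\varphi=c_*$ and $d\varphi=0$. So the immersion is an embedding if $c_*\neq0$, and its isotopy class then depends only on the sign of $c_*$.

Let $\Lambda_0$ come from a front with $z_2=0$ and $z_3=c$ near $c=0$. Its double locus is $K$, and over a neighbourhood of $K$ the two sheets in question are the zero section and $j^1\varphi$. Choose a function $b$ supported in this neighbourhood and equal to 1 near $K$. Define $\Lambda_t$ by replacing $j^1\varphi$ with $j^1(\varphi+tb)$. For small $t\neq0$ it is embedded, and isotopic to the Legendrian given by a front with $c_*=-t$.

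The front $z=\pm(\varphi+1)^{3/2}$ defines a Legendrian embedding of $\Gamma$. Its double comes from a front as above with $c_*$ close to $-1$, and is therefore isotopic to $\Lambda_\varepsilon$. The isotopy respects the identification of both with $Y=\partial U$. As $\Gamma$ has a handle decomposition with indices at most 2, Lemma \ref{lem:double} shows that $M_+$ is obtained from $D^*X$ by attaching subcritical handles.

By Proposition \ref{prop:top}, the inclusion $X\to M_+\simeq\mathbf W$ is a homotopy equivalence. The attached handles thus form a simply connected $h$-cobordism, which is a smooth product. By \cite[Corollary 14.2]{CE}, a flexible Weinstein structure on a product cobordism of dimension greater than 4 is homotopic to one without critical points. This applies in particular to subcritical structures, so $\widehat M_+\cong T^*X$. The front $z=\pm(1-\varphi)^{3/2}$ gives $\widehat M_-\cong T^*X'$ in the same way. \qed

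\section{Collapsing a strip}\label{sec:collapse}
We use Gromov's $h$-principle for subcritical isotropic immersions into a contact manifold, in its relative, parametric and $C^0$-dense form \cite{EM}. We apply it to 3-manifolds in the contactization of $\widehat M_\pm$. A generic path of such immersions projects to an exact isotopy of embeddings in $\widehat M_\pm$, because $3+3+1<8$. This isotopy extends to a Hamiltonian isotopy.

\subsection{Embeddings of Liouville domains}
For simply connected Liouville domains, we write $e:M\rightsquigarrow M'$ for a symplectic embedding of a neighbourhood of $\core(M)$ into $\widehat M'$. After conjugating with the Liouville flows, which changes $e$ by an isotopy, we may assume that it is defined on any given compact subset of $\widehat M$. So such embeddings can be composed up to isotopy. By simple connectivity, their isotopies are induced by compactly supported Hamiltonian isotopies.

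\begin{lem}\label{lem:mazur}
If $e:M\rightsquigarrow M'$ has a two-sided inverse $e'$ up to isotopy, then $\widehat M$ and $\widehat M'$ are symplectomorphic.
\end{lem}
\begin{proof}
We choose exhaustions by Liouville domains $M_k$ and $M_k'$ inductively. Given $e_k:M_k\to\widehat M'$ isotopic to $e$, let $M_k'$ contain its image. Represent $e'$ on $M_k'$, and correct it by a Hamiltonian diffeomorphism to a map $e_k'$ for which $e_k'e_k$ is the inclusion. Let $M_{k+1}$ contain the image of $e_k'$, and find $e_{k+1}$ in the same way, with $e_{k+1}e_k'$ the inclusion. Then $e_{k+1}$ extends $e_k$, and its image contains $M_k'$. The union of the $e_k$ is the required map.
\end{proof}

Write $W\smallsetminus\core(W)=\partial W\times(0,1]$, with coordinate $\rho$ on the second factor, and let $W(a)=\core(W)\cup\{\rho\le a\}$. Put $L=X_0\cup(Y\times(0,1])$. The cylinders over $\Lambda_{\pm\varepsilon}$ and the zero section of $T^*X_0$ form Lagrangian embeddings $L_\pm:L\to M_\pm$. For every $a$, the core of $M_\pm$ lies in $W(a)\cup L_\pm$.

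Consider a Lagrangian embedding of $L$ in $\widehat M_+$ or $\widehat M_-$ which avoids $\core(W)$ and agrees with $L_\pm$ for small $\rho$. By Weinstein's neighbourhood theorem, it extends to an embedding of $M_\pm$ which is the identity on some $W(a)$. The extension is unique up to isotopy, and the same holds in families. \emph{From now on, all Lagrangians and isotopies avoid $\core(W)$, and all isotopies are stationary for small $\rho$.}

\subsection{The immersions $L_\tau$}
The symplectization of $J^1H$ is $T^*(H\times\R_{>0})$, and the cylinder over $j^1g$ is the graph of $d(\rho g)$. Fix a small $t_0>0$ and take $\varepsilon\ll t_0$. Let $\tau:(0,1]\to\R$ satisfy $|\tau'|\le t_0$ and equal $\varepsilon\rho$ or $-\varepsilon\rho$ near each end. In the cylinder over $\Lambda_0$, replace the graph of $d(\rho\varphi)$ by that of
\[
d\big(\rho\varphi(x)+b(x)\tau(\rho)\big).
\]
This defines an exact Lagrangian immersion $L_\tau:L\to M_\pm$, where the sign is that of $\tau$ near $\rho=1$.

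Its double locus is $K\times\operatorname{Crit}(\tau)$. The \emph{action} of the component $K\times\{\rho_1\}$, that is, the difference between the primitives on the two sheets, is $\tau(\rho_1)$ up to sign. The flow of $\zeta$ for time $\log\rho$ turns $\rho\varphi$ into $\varphi$. So near $K\times\{\rho_1\}$ there is a \emph{standard chart} in $T^*(\R^3\times\R)$, in which the two sheets are the zero section and the graph of $dG$, where
\[
G(x,\rho)=\varphi(x)+\tau(\rho).
\]
We regard $G$ as defined for all $x\in\R^3$. If the critical point $\rho_1$ is nondegenerate, the Morse lemma shows that this model depends only on whether $\rho_1$ is a minimum or a maximum.

\subsection{Strips}
Let $E_0=Q\cap\varphi^{-1}(0)$ and $Q_\lambda=Q\cap\{|\varphi|\le\lambda\}$. Flowing along $\xi$ gives diffeomorphisms $Q\to Q_\lambda$ which are the identity near $E_0$ and carry levels of $\varphi$ to levels of $\varphi$. So the finite 2-complex $E_0=\bigcap Q_\lambda$ is contractible. Transport the function $x_3$ by these diffeomorphisms, and reparametrize its values in the same way as those of $\varphi$. This gives functions $h_\lambda$, depending smoothly on $\lambda\in(0,1]$, such that
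\begin{equation}\label{eq:h}
dh_\lambda\neq0\text{ everywhere},\qquad \operatorname{supp}(h_\lambda-\varphi)\subset\inte Q_\lambda,\qquad|h_\lambda-\varphi|\le2\lambda .
\end{equation}

Let $\rho_1$ be an isolated critical point of $\tau$, and put
\[
E=E_0\times\{\rho_1\},\qquad S=\{s\,dG_q\mid q\in E,\ 0\le s\le1\}\subset T^*\R^4 .
\]
As $G$ is constant on $E$, the set $S$ is an isotropic 3-manifold with corners away from $K$. We write $\partial S$ for the part where $s\in\{0,1\}$. It consists of two copies of $E$ glued along $K$, so it is simply connected.

\begin{defn}
A \emph{strip} at $K\times\{\rho_1\}$ is a symplectic embedding $\Psi$ of a neighbourhood of $S$ into $\widehat M_\pm\smallsetminus\core(W)$. It must agree with the standard chart near $K\times\{\rho_1\}$, and take the zero section and the graph of $dG$ to sheets of the Lagrangian. It is \emph{clean} if $\Psi(S)$ meets no other sheet.
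\end{defn}

\begin{lem}\label{lem:exist}
If $\rho_1$ is the only critical point of $\tau$, then $L_\tau$ has a clean strip.
\end{lem}
\begin{proof}
The embeddings $j_0,j_1$ of Proposition \ref{prop:top} extend the two sheets of the standard chart over a neighbourhood of $E$. By Weinstein's theorem we obtain $\Psi$ near $\partial S$. Since $E_0$ is contractible and $K$ is connected, $H^i(S,\partial S)$ vanishes for $i\ne3$ and equals $H^1(K)$ for $i=3$. The obstruction to extending $\Psi$ continuously over $S$ is the difference of the two null-homotopies of $K$, which is zero. Its differential then extends as a symplectic bundle isomorphism, because $\pi_2U(4)=0$. The $h$-principle and the isotropic neighbourhood theorem now give $\Psi$. By general position it is injective and misses $\core(W)$, and it is clean because $3+4<8$.
\end{proof}

\subsection{The local model for the collapse}\label{sec:model}
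Fix a clean strip and put $c_0=\tau(\rho_1)$. There are a neighbourhood $V$ of $E$ and a number $\mu>0$ such that the fibrewise convex set
\[
\mathcal N=\{(q,p)\mid q\in V,\ \operatorname{dist}(p,[0,1]\,dG_q)<\mu\}
\]
meets no other sheet. We choose the following data in order.
\begin{enumerate}
\item A small closed interval $J$ around $\rho_1$, and a cut-off function $\chi=\chi_1(x_1,x_2)\chi_2(\rho)$. It equals 1 on $B^2\times\R\times J$ and is supported in a slightly larger set of this form.
\item A number $\delta_1>0$, smaller than $|\tau-c_0|$ on $\operatorname{supp}\chi_2\smallsetminus\inte J$, such that the set $\operatorname{supp}\chi\cap\{|G-c_0|\le\delta_1\}$ is compact in $V$.
\item Numbers $\eta>0$ and $0<\delta\ll\eta\delta_1$ with $\eta|dG|+\delta|d\chi|<\mu$ on that set.
\item A function $\psi$ with $\psi(t)=c_0$ for $|t-c_0|\le\delta$ and $\psi(t)=t$ for $|t-c_0|\ge\delta_1$. It satisfies $0\le\psi'\le1+\eta$ and $|\psi(t)-t|\le\delta$.
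\end{enumerate}
Put
\[
\Omega=\{(x,\rho)\in Q\times J\mid |G-c_0|\le\delta\}.
\]
Let $\mathcal G$ be the space of functions on $V$ that have no critical points and equal $G$ outside a compact subset of $\inte\Omega$. For $G'\in\mathcal G$ and $0<s\le1$ define
\[
F_s(G')=G'+(1-s)\,\chi\cdot(\psi\circ G'-G').
\]

\begin{lem}\label{lem:flat}
The function $F_s(G')$ has no critical points. It equals $G$ outside a compact subset of $V$, and equals $c_0+s(G'-c_0)$ on $\Omega$. The graph of its differential lies in $\mathcal N$ for small $s$, uniformly over compact subsets of $\mathcal G$. If the graph of $dG'$ lies in $\mathcal N$, this holds for all $s$.
\end{lem}
\begin{proof}
Having no critical points, $G'$ takes its extreme values over $\Omega$ on $\partial\Omega$. So $|G'-c_0|\le\delta$ on $\Omega$, and the formula there follows. Outside $\Omega$ we have $G'=G$, and
\[
dF_s(G')=a\,dG+(1-s)(\psi\circ G-G)\,d\chi,\qquad 0<a\le1+\eta .
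\]
By (3) this lies in $\mathcal N$. Where the second term is non-zero, (1) and (2) imply $x\notin K$. Since $\xi\chi=0$, we then have
\begin{equation}\label{eq:mono}
\xi F_s(G')=a\,\xi\varphi>0 .
\end{equation}
The remaining claims hold because $\mathcal N$ is fibrewise convex and contains a fibrewise neighbourhood of the zero section.
\end{proof}

Let $\sigma(\rho)\in[0,1]$ be supported close to $\rho_1$ and equal to 1 near $\rho_1$, and put
\begin{equation}\label{eq:G'}
G'=G+\sigma\cdot(h_\lambda-\varphi).
\end{equation}
Where $\sigma=1$, the $x$-derivative of $G'$ is non-zero by \eqref{eq:h}. On the rest of $\operatorname{supp}\sigma$, its $\rho$-derivative is $\tau'+O(\lambda)$. Hence $G'\in\mathcal G$ for small $\lambda$.

\begin{defn}
To \emph{collapse} the strip means to replace the graph of $dG$ by that of $dG''$, where $G''=F_s(G')$, the function $G'$ is given by \eqref{eq:G'}, and $s$ is small.
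\end{defn}

This removes the double locus $K\times\{\rho_1\}$ and creates no new double points. It can be done in an arbitrarily small neighbourhood of $\Psi(S)$.

\begin{lem}\label{lem:indep}
Up to an exact isotopy supported near the strip, the collapse is independent of all choices. A path of Lagrangians with clean strips gives a path of collapsed Lagrangians.
\end{lem}
\begin{proof}
It suffices to compare one set of choices with a much smaller one. The function $G''$ given by the smaller choices belongs to the space $\mathcal G$ of the larger ones, and the graph of $dG''$ lies in the larger $\mathcal N$. By Lemma \ref{lem:flat}, it is isotopic there to the graph of $dF_s(G'')$. Within $\mathcal G$, we can join $G''$ to a function \eqref{eq:G'} by letting its own parameter $s$ tend to 1. Any two functions \eqref{eq:G'} are joined by decreasing $\lambda$ and interpolating $\sigma$. Now apply $F_s$ to the whole path, with $s$ small. The second statement follows by compactness.
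\end{proof}

For $\kappa\in[0,1]$ we may instead move both sheets, to the graphs of
\begin{equation}\label{eq:kappa}
\kappa\,dG-\kappa\,dG''\qquad\text{and}\qquad\kappa\,dG+(1-\kappa)\,dG''.
\end{equation}
These are disjoint and lie in $\mathcal N$. So all values of $\kappa$ give isotopic results.

\section{Crossing a strip}\label{sec:cross}

\begin{prop}\label{prop:cross}
Let $L_u$, $u\in[0,1]$, be an exact regular homotopy whose double locus has two components $K'$ and $K''$. Suppose that both have standard charts, for nondegenerate critical points, which depend smoothly on $u$. Suppose also that the action of $K''$ is constant. Let $\Psi_u$ be strips at $K'$ which are clean for $u=0$ and $u=1$. Then a Hamiltonian isotopy takes the collapse of $L_0$ along $\Psi_0$ to the collapse of $L_1$ along $\Psi_1$, and matches the standard charts at $K''$.
\end{prop}
\begin{proof}
By the Morse lemma we may assume that the model $G$ at $K'$ does not depend on $u$. Let $R_u$ denote the other sheets of $L_u$, as seen in the chart $\Psi_u$.

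\emph{Step 1: Normal form for the crossings.} Near a point of $E\smallsetminus K$, take coordinates $y_1,y_2$ on $E_0$ and extend them to be constant along $\xi$. Put $y_3=\rho-\rho_1$ and $y_4=G-c_0$. Write $y'=(y_1,y_2,y_3)$, and let $(p',p_4)$ be the dual coordinates. The two model sheets are $\{p'=0,\ p_4=0\}$ and $\{p'=0,\ p_4=1\}$, and
\[
S=\{y_3=y_4=0,\ p'=0,\ 0\le p_4\le1\}.
\]

After perturbing the strips, $R_u$ meets $S$ for only finitely many $u$. Each time it does so at a single point, which lies over the interior of $E\smallsetminus K$ and has $p_4=\kappa$, say. There are two cases.
\begin{itemize}
\item If $0<\kappa<1$, the family $R_u$ crosses $S$ transversely.
\item If $\kappa\in\{0,1\}$, the point belongs to $K''$, and an open edge of $K''$ crosses $E$ transversely inside a model sheet. By Lemma \ref{lem:phi}(3), $R_u$ meets that sheet cleanly along the edge.
\end{itemize}
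Generically $(y_4,p')$ are coordinates on $R_u$ near the point. In the second case this just means that the edge is transverse to the levels of $G$. Hence
\[
R_u=\{y'=\partial q_u/\partial p',\ p_4=-\partial q_u/\partial y_4\}
\]
for functions $q_u(y_4,p')$ with $q_u(0,0)=0$.

Shift and orient the parameter so that the crossing happens at $u=0$ and $y=0$, and so that $y_3$ increases with $u$ at the point $y_4=0$, $p'=0$ of $R_u$. Using a cut-off near the origin in $(u,y_4,p')$, interpolate linearly between $q_u$ and $up_3-\kappa y_4$. At $y_4=0$, $p'=0$ the coordinate $y_3$ keeps the sign of $u$, so no new crossings arise. In the first case $p_4$ stays near $\kappa$, so $R_u$ still misses the model sheets. In the second case the two functions agree at $p'=0$. The deformation is then generated by a Hamiltonian which vanishes on the sheet containing the edge, so it merely transports the standard chart at $K''$.

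We may therefore assume that, near the crossing and for $|u|\le u_0$,
\[
R_u=\{y'=(0,0,u),\ p_4=\kappa\}.
\]
After translating the fibres by $-\kappa\,dG$, this is the conormal bundle of the curve $\gamma_u=\{y'=(0,0,u)\}$, which is a trajectory of $\xi$.

\emph{Step 2: Passing a crossing.} Choose $\mathcal N$ so small that it misses $R_{\pm u_0}$ and meets the other $R_u$ only where the normal form holds. Use the version \eqref{eq:kappa} of the collapse. In the translated coordinates the two sheets are the graphs of $-\kappa\,dG''$ and $(1-\kappa)\,dG''$.

For $a\neq0$, the graph of $a\,dG''$ meets the conormal bundle of a curve exactly where $dG''$ vanishes on the tangent to the curve. By \eqref{eq:mono}, this does not happen along $\gamma_u$ outside the support of $G'-G$. Take $\sigma$ supported in $|y_3|<u_1$, where $\rho_1\pm u_1\in\inte J$. Then only the parameters $|u|\le u_1$ need attention, and only the part of $R_u$ over $\Omega$.

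The function $G'$ is a submersion on $\Omega$ and on its side faces. On the faces $\rho\in\partial J$ this holds because $\varphi\ne0$ there, by the choice of $\delta_1$. On one of the faces $G=c_0\pm\delta$ the function $\varphi$ never vanishes, so that face is a copy of $B^2\times J$. Therefore
\[
(\Omega,G')\cong\big(B^3\times[c_0-\delta,c_0+\delta],\ \text{projection}\big).
\]
For $|u|\le u_1$ the curves $\gamma_u$ cross $\Omega$ from bottom to top, and $G'$ increases along them for $u$ near $\pm u_1$. Arcs along which $G'$ increases are graphs in the product, so they form a convex set. Hence there is a family $\tilde\gamma_u$ of such arcs which agrees with $\gamma_u$ near $\partial\Omega$ and for $u$ near $\pm u_1$.

The space of embedded arcs in $B^4$ with fixed germs at their ends is simply connected \cite{Budney}. So the paths $\gamma_u$ and $\tilde\gamma_u$ are homotopic rel endpoints, through embedded arcs with the prescribed germs. By isotopy extension there are isotopies $\Theta_{u,t}$, $t\in[0,1]$, compactly supported in $\inte\Omega$, with $\Theta_{u,1}(\gamma_u)=\tilde\gamma_u$. They are trivial for $u$ near $\pm u_1$.

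Lift them to the cotangent bundle, and cut off their Hamiltonians in the fibre direction so that they are supported in $\mathcal N$. Apply the resulting flows to $R_u$, and call the result $\tilde R_u$. For some $\mu'>0$, the part of $\tilde R_u$ in $\{|p|<\mu'\}$ over $\Omega$ lies in the conormal bundle of $\tilde\gamma_u$. None of this depends on $s$. Now take $s$ so small that $|dG''|=s|dG'|<\mu'$ on $\Omega$. Then $\tilde R_u$ misses the graph of $a\,dG''$ for each non-zero $a\in\{-\kappa,1-\kappa\}$.

If $\kappa\in\{0,1\}$, the remaining sheet is the zero section. The Hamiltonians vanish on it, so again they merely transport the standard chart at $K''$. Thus we have passed the crossing without creating double points or changing the action of $K''$.

\emph{Step 3: Conclusion.} Between the crossings we use Lemma \ref{lem:indep}. We obtain an exact regular homotopy between the two collapsed Lagrangians, with double locus $K''$ and a smooth family of standard charts there. It is generated by a time-dependent function on $L$. On each of the two sheets through $K''$, this function agrees up to a constant with a Hamiltonian generating the family of charts. The two constants are equal, because the action of $K''$ does not change. So these functions extend to a single Hamiltonian on $\widehat M_\pm$.
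\end{proof}

\section{Reversing the construction}\label{sec:reverse}
Suppose that $\tau$ has a single critical point, which is nondegenerate. Its signs near the two ends are then opposite. Collapsing a clean strip for $L_\tau$ gives an embedded Lagrangian, and hence an embedding $M_-\rightsquigarrow M_+$ or $M_+\rightsquigarrow M_-$. We call these embeddings \emph{elementary}. They exist by Lemma \ref{lem:exist}. They are homotopy equivalences, since each is homotopic to the identification $M_-\simeq\mathbf W\simeq M_+$ or to its inverse.

\begin{prop}\label{prop:inverse}
For every elementary embedding $e$ there is an elementary embedding $e'$ such that $e\circ e'$ is isotopic to the identity.
\end{prop}
\begin{proof}
The two directions are symmetric, so let $e:M_-\rightsquigarrow M_+$ come from $\tau$, with minimum $\rho_1$, and from a clean strip $\Psi$. Choose $a$ so small that the strip misses $W(a)$ and $\tau=-\varepsilon\rho$ on $(0,a]$. We may take $e$ to be the identity on $W(a)$.

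\emph{Step 1: A second double locus.} Choose functions $\tau_u$, $u\in[0,2]$, with $|\tau_u'|\le t_0$ and equal to $\varepsilon\rho$ near both ends, as follows.
\begin{itemize}
\item $\tau_0=\tau$ for $\rho\ge a/2$, and $\tau_2=\varepsilon\rho$.
\item For $u<1$ the critical points of $\tau_u$ are a nondegenerate minimum at $\rho_1$ and a nondegenerate maximum at some $\rho_2(u)<\rho_1$. The value at the maximum is a small positive constant, independent of $u$.
\item The two critical points merge at $\rho_1$ when $u=1$, and there are none for $u>1$.
\end{itemize}
To construct the family, first raise the minimum to just below the value at the maximum, and then move the maximum towards it. Write $L_u=L_{\tau_u}$ and $G_u=\varphi+\tau_u$. Note that $L_2=L_+$.

The set $S$ at $\rho_1$ is the same for all $u\le1$, and $\Psi$ is a clean strip for $L_0$. Away from $K\times\{\rho_1\}$, the two copies of $E$ in $L$ generically meet the two copies of $K\times(0,1]$ in finitely many points, which lie over distinct points of $K\times(0,1]$. After perturbing $\Psi$, no $L_u$ identifies two of these points. Weinstein's theorem then deforms $\Psi$ near $\partial S$ so that it follows the two sheets of $L_u$ and remains standard near $K\times\{\rho_1\}$. As $\partial S$ is simply connected, this deformation extends to a Hamiltonian isotopy.

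We obtain charts $\Psi_u$ for the models $G_u$, for $u$ from $0$ to slightly beyond $1$. For $u\le 1$ they are strips at $K\times\{\rho_1\}$. By general position they avoid $\core(W)$, and $\Psi_1$ is clean.

\emph{Step 2: The two collapses cancel.} Choose the data of Section \ref{sec:model} for $\Psi_1$. The same $\mathcal N$, $\chi$ and $\psi$ work for all $u$ close to 1. We write $\mathcal G_u$ for the corresponding spaces of functions. Fix $u_1<1$ close to 1. Then $\Psi_{u_1}$ restricts to disjoint clean strips at $\rho_1$ and at $\rho_2(u_1)$. We claim that collapsing both gives a Lagrangian isotopic to $L_+$.

Perform both collapses with very small data. They replace $G_{u_1}$ by a function $G''\in\mathcal G_{u_1}$ for which the graph of $dG''$ lies in $\mathcal N$. By Lemma \ref{lem:flat} we may replace it by $F_s(G'')$. In $\mathcal G_{u_1}$, the function $G''$ is joined to
\[
G_{u_1}+(\sigma_1+\sigma_2)(h_\lambda-\varphi),
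\]
where $\sigma_1$ and $\sigma_2$ are the cut-off functions at the two critical points. For small $\lambda$ we can now do the following without creating critical points.
\begin{itemize}
\item Interpolate from $\sigma_1+\sigma_2$ to a function $\sigma$ equal to 1 near $[\rho_2(u_1),\rho_1]$.
\item Increase $u$ to some $u_2$ slightly larger than 1.
\item Deform $\sigma$ to zero, which is possible since $\tau_{u_2}$ has no critical points.
\end{itemize}
Applying $F_s$ with small $s$ to this path gives an isotopy of embedded Lagrangians. It ends at the Lagrangian given by $F_s(G_{u_2})$. Letting $s$ tend to 1 and then $u$ tend to 2, we reach $L_+$. This proves the claim.

\emph{Step 3: Separating the double loci.} Let $L^*_u$, for $u=0$ and $u=u_1$, be the result of collapsing only the strip at $\rho_1$. By Proposition \ref{prop:cross}, a Hamiltonian isotopy takes $L^*_{u_1}$ to $L^*_0$ and respects the standard charts at the remaining double locus. It carries the strip at $\rho_2(u_1)$ to a clean strip $\Psi'$ for $L_0^*$. By Step 2, the collapse of $L_0^*$ along $\Psi'$ is isotopic to $L_+$.

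Let $\tilde\tau$ equal $\tau_0$ on $(0,a]$ and $-\varepsilon\rho$ on $[a,1]$. It has a single critical point, a nondegenerate maximum. The immersion $L_{\tilde\tau}$ lies in $C=W(a)\cup L_-\subset M_-$, and by construction
\[
L_0^*=e\circ L_{\tilde\tau}.
\]

\emph{Step 4: Moving the strip into the image of $e$.} Let $O'\subset\inte O$ be compact regular neighbourhoods of $e(C)$ inside the image of $e$. The inclusion $O\to\widehat M_+$ is a homotopy equivalence of simply connected spaces, and $O$ has a 4-dimensional spine. So $\partial O'$ and $\widehat M_+\smallsetminus\inte O'$ are simply connected. By excision, the inclusion of the first in the second is a homotopy equivalence.

The part of $\Psi'(S)$ outside $O'$ can therefore be homotoped, rel boundary and away from $e(C)$, into $\inte O$. Formal isotropic data lift along any homotopy. So the $h$-principle approximates this homotopy by an exact isotopy of isotropic embeddings. Extend it to a Hamiltonian isotopy supported away from $e(C)$. This isotopy fixes $L_0^*$, and takes $\Psi'$ to a clean strip $\Psi''$ contained in the image of $e$.

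Now $e^{-1}\circ\Psi''$ is a clean strip for $L_{\tilde\tau}$. Let $e':M_+\rightsquigarrow M_-$ be the elementary embedding it defines. The composite $e\circ e'$ is the identity near $\core(W)$, and it sends $L_+$ to the collapse of $L_0^*$ along $\Psi''$. By Step 3 and Lemma \ref{lem:indep}, this Lagrangian embedding is isotopic to $L_+$. Hence $e\circ e'$ is isotopic to the identity.
\end{proof}

\subsection{Proof of Theorem \ref{thm:invert}}
Let $e$ be elementary. Applying Proposition \ref{prop:inverse} twice gives $e'$ and $e''$ with $e\circ e'\simeq\mathrm{id}$ and $e'\circ e''\simeq\mathrm{id}$. Then $e\simeq e\circ e'\circ e''\simeq e''$, so $e'$ is a two-sided inverse of $e$. Lemma \ref{lem:mazur} completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:main}}
If $X$ and $X'$ are homeomorphic, Theorems \ref{thm:legendrian} and \ref{thm:invert} give symplectomorphisms
\[
T^*X\cong\widehat M_+\cong\widehat M_-\cong T^*X' .
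\]
Conversely, a symplectomorphism $T^*X\cong T^*X'$ makes $X$ and $X'$ homotopy equivalent. As both are smooth, closed and simply connected, they are homeomorphic by Freedman's theorem \cite{Freedman}. \qed

\begin{thebibliography}{99}
\bibitem{Abouzaid} M. Abouzaid, \emph{Framed bordism and Lagrangian embeddings of exotic spheres}, Ann. of Math. 175 (2012).
\bibitem{AK} M. Abouzaid and T. Kragh, \emph{Simple homotopy equivalence of nearby Lagrangians}, Acta Math. 220 (2018).
\bibitem{AG} D. \'Alvarez-Gavela, \emph{Framed bordism of Lagrangian homotopy spheres via generating functions}, arXiv:2606.02409.
\bibitem{Arnold} V. I. Arnold, \emph{First steps in symplectic topology}, Russian Math. Surveys 41 (1986).
\bibitem{Avdek} R. Avdek, \emph{Liouville hypersurfaces and connect sum cobordisms}, J. Symplectic Geom. 19 (2021).
\bibitem{Budney} R. Budney, \emph{A family of embedding spaces}, Geom. Topol. Monogr. 13 (2008).
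\bibitem{Casson} A. Casson, \emph{Three lectures on new infinite constructions in 4-dimensional manifolds}, Progr. Math. 62, Birkh\"auser, 1986.
\bibitem{CE} K. Cieliebak and Y. Eliashberg, \emph{From Stein to Weinstein and back}, AMS Colloq. Publ. 59, 2012.
\bibitem{Courte} S. Courte, \emph{Contact manifolds with exact symplectomorphic symplectizations}, Geom. Topol. 18 (2014).
\bibitem{CoEk} S. Courte and T. Ekholm, \emph{Lagrangian fillings and complicated Legendrian unknots}, J. Symplectic Geom. 16 (2018).
\bibitem{DR} G. Dimitroglou Rizell, \emph{Legendrian ambient surgery and Legendrian contact homology}, J. Symplectic Geom. 14 (2016).
\bibitem{EKS} T. Ekholm, T. Kragh and I. Smith, \emph{Lagrangian exotic spheres}, J. Topol. Anal. 8 (2016).
\bibitem{EGL} Y. Eliashberg, S. Ganatra and O. Lazarev, \emph{Flexible Lagrangians}, Int. Math. Res. Not. (2020).
\bibitem{EG91} Y. Eliashberg and M. Gromov, \emph{Convex symplectic manifolds}, Proc. Sympos. Pure Math. 52 (1991).
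\bibitem{EG98} Y. Eliashberg and M. Gromov, \emph{Lagrangian intersection theory: finite-dimensional approach}, Amer. Math. Soc. Transl. Ser. 2, 186 (1998).
\bibitem{EM} Y. Eliashberg and N. Mishachev, \emph{Introduction to the $h$-principle}, Grad. Stud. Math. 48, AMS, 2002.
\bibitem{EMu} Y. Eliashberg and E. Murphy, \emph{Lagrangian caps}, Geom. Funct. Anal. 23 (2013).
\bibitem{FS} R. Fintushel and R. Stern, \emph{Knots, links, and 4-manifolds}, Invent. Math. 134 (1998).
\bibitem{Freedman} M. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982).
\bibitem{Haug} L. Haug, \emph{Lagrangian antisurgery}, Math. Res. Lett. 27 (2020); arXiv:1511.05052.
\bibitem{Knapp} A. Knapp, \emph{Symplectic structures on the cotangent bundles of open 4-manifolds}, arXiv:1209.3045.
\bibitem{MS} D. McDuff and D. Salamon, \emph{Introduction to symplectic topology}, 3rd ed., Oxford University Press, 2017.
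\bibitem{MeS} P. Melvin and H. Schwartz, \emph{Higher order corks}, Invent. Math. 224 (2021).
\bibitem{OpenAI} OpenAI, \emph{A counterexample to the nearby Lagrangian conjecture}, preprint, September 2026.
\bibitem{Wall} C. T. C. Wall, \emph{On simply-connected 4-manifolds}, J. London Math. Soc. 39 (1964).
\end{thebibliography}
\end{document}
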